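\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}

\title{Symmetry, Sign Changes, and Nodal Domains on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Magee proved that Hecke eigenfunctions of even degree $l$ on the sphere have $\gg l^{1/4-\e}$ nodal domains on average, and $\gg l^{1/12-\e}$ individually under the generalized Lindel\"of hypothesis. We obtain both theorems from one short elementary argument. It shows, unconditionally, that every such eigenfunction has $\gg l^{1/4-\e}$ nodal domains.
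\end{abstract}

\maketitle

\section{Introduction}

Give the unit sphere $S^2$ its rotation invariant probability measure, and let $\cH_l$ be the space of spherical harmonics of degree $l$. The nodal domains of a real $f\in\cH_l$ are the components of $\{f\neq0\}$, and $\cN(f)$ denotes their number. Examples of Lewy \cite{LEWY} show that $\cN(f)$ need not grow with $l$. This paper concerns an arithmetic family for which it does.

Identify $S^2$ with the set of quaternions $x_1\qi+x_2\qj+x_3\qk$ of length one. A nonzero quaternion $\g$ acts on it by the rotation $\g.x=\g x\g^{-1}$. Let
\[
\cO=\Z\qi+\Z\qj+\Z\qk+\Z\,\tfrac12(1+\qi+\qj+\qk)
\]
be the Hurwitz order and put $\cO(n)=\{\g\in\cO:|\g|^2=n\}$, so that $\cO(1)=\cO^\times$ is the group of 24 units. For odd $n$ the normalized Hecke operator is
\[
[T_nf](x)=\frac1{24\sqrt n}\sum_{\g\in\cO(n)}f(\g.x).
\]
These operators preserve $\cH_l$, are self-adjoint, and obey the classical relations \cite{EICH}
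\begin{equation}\label{eq:hecke}
T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}.
\end{equation}
In particular $T_n=T_nT_1$, where $T_1$ is the orthogonal projection onto the invariant subspace $\cH_l^{\cO^\times}$. A \textit{Hecke eigenfunction} is a nonzero real $\vp\in\cH_l^{\cO^\times}$ with $T_n\vp=\lambda_\vp(n)\vp$ for every odd $n$. We let $\cB_l$ be any orthonormal basis of $\cH_l^{\cO^\times}$ made up of such functions. The main results of \cite{MAGEE}, Theorems 1.3 and 1.5 there, are as follows. (The basis $\cB_2$ is empty.)

\begin{thm}[Magee]\label{magee}
Let $l\geq4$ be even and $\e>0$.
\begin{enumerate}
\item One has $\sum_{\vp\in\cB_l}\cN(\vp)\gg_\e l^{5/4-\e}$.
\item Under the generalized Lindel\"of hypothesis, $\cN(\vp)\gg_\e l^{1/12-\e}$ for every Hecke eigenfunction $\vp$ of degree $l$.
\end{enumerate}
\end{thm}

The two parts have separate proofs in \cite{MAGEE}. The first uses VanderKam's lattice point count \cite{VAND}, estimates for points of small height and their stabilizers, and an `annihilator' in the pre-trace formula. The second follows Ghosh, Reznikov and Sarnak \cite{GRS}. It uses VanderKam's $L^\infty$ bound, an adelic period formula of Waldspurger type with its local factors, and bounds for $L$-functions. We replace both proofs by a single argument, which gives more.

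\begin{thm}\label{main}
For every $\e>0$ and every Hecke eigenfunction $\vp$ of even degree $l$,
\[
\cN(\vp)\gg_\e l^{1/4-\e}.
\]
\end{thm}

\begin{coro}\label{coro}
Both parts of Theorem \ref{magee} hold, and the second needs no hypothesis on $L$-functions.
\end{coro}

Here is an outline. As in \cite{GRS,MAGEE}, it is enough to find sign changes on the equator
\[
\cC=\{e^{\qi\theta}\qj:\theta\in\R\}=S^2\cap\{x_1=0\}.
\]
The main observation is that $\cO^\times$ permutes the three coordinate axes, so exactly one third of the squared angular momentum of $\vp$ is about the axis of $\cC$. This forces the values of $\vp$ at points of $\cC$ a certain distance $h\asymp1/l$ apart to be negatively correlated (Proposition \ref{correlation}). Hence $\vp|_{\cC}$ has $L^2$ mass $\gg1$ within distance $h$ of its sign changes. On the other hand, amplification shows that a subset of $\cC$ carrying this much mass has length $\gg l^{-3/4-\e}$ (Proposition \ref{mass}). So there are $\gg l^{1/4-\e}$ sign changes.

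Several of these ideas come from earlier work. The use of correlations to detect sign changes goes back to Jang and Jung \cite{JJ} and Jung and Young \cite{JY}. Closest to our argument is the recent unconditional bound of Zenz \cite{ZENZ} for Maass forms on the modular surface, and the passage from a negative correlation to mass near the sign changes is taken from \cite[Section 3]{ZENZ}. In those papers the information about correlations comes from quantum unique ergodicity. On the sphere that is a conjecture \cite{BSSP}; see \cite{SG} for recent conditional results. What appears to be new here is that a finite symmetry group can take its place. Amplification in this context is due to Iwaniec and Sarnak \cite{IS} and was brought to the sphere in \cite{VAND}. Hecke operators were used to bound the mass of small sets by Bourgain and Lindenstrauss \cite{BL}, and geodesic restrictions by Marshall \cite{MAR}.

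No result of these papers is assumed. Besides \eqref{eq:hecke}, we use only textbook facts, which are stated where they are needed.

\section{Topology of nodal domains along the equator}

The unit $\qi$ acts on $S^2$ as the half-turn $(x_1,x_2,x_3)\mapsto(x_1,-x_2,-x_3)$. Harmonics of even degree are even functions. So for even $l$, every $f\in\cH_l^{\cO^\times}$ is invariant under the reflection $x_1\mapsto-x_1$ in $\cC$.

The following reduction is essentially that of \cite{GRS}. We prove it with the bound of Davenport and Schinzel \cite{DS} for words without alternations, which requires no information on the structure of the nodal set.

\begin{lemma}\label{topology}
Let $f:S^2\to\R$ be continuous and invariant under reflection in $\cC$. Suppose that $y_1,\dots,y_k$, where $k\geq2$, lie in this order on $\cC$ and that $f(y_a)f(y_{a+1})<0$ for $1\leq a<k$. Then $\cN(f)\geq(k+1)/2$.
\end{lemma}

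\begin{proof}
Form the word $D_1\cdots D_k$, where $D_a$ is the nodal domain containing $y_a$. Adjacent letters differ. A path in a nodal domain with endpoints on $\cC$ remains in that domain when folded into a closed hemisphere by $x_1\mapsto|x_1|$. Two paths in a closed disc with interlacing endpoints on the boundary must meet. Hence the word has no subsequence $D,D',D,D'$ with $D\neq D'$.

We show by induction that a word of length $k\geq1$ with these two properties has at least $(k+1)/2$ distinct letters. The case $k=1$ is clear. If the first letter $D$ does not recur, delete it and apply the inductive hypothesis. Otherwise write the word as $DUV$, where $U$ is nonempty and free of $D$, and $V$ begins with $D$. The words $U$ and $V$ can have no letter in common, so there are at least $(|U|+1)/2+(|V|+1)/2=(k+1)/2$ letters.
\end{proof}

\section{A Diophantine estimate}

Since we only consider points of $\cC$, counting quaternions reduces to counting lattice points in the plane. Recall that, uniformly in positive integers $a,b,k$,
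\begin{equation}\label{eq:binary}
\#\{(r,s)\in\Z^2:ar^2+bs^2=k\}\ll_\e k^\e.
\end{equation}
Indeed, if $a>k$ then $r=0$. If $a\leq k$, note that $ar+s\sqrt{-ab}$ is an integer of norm $ak\leq k^2$ in an imaginary quadratic field. There are at most $6\tau(ak)$ such integers, where $\tau$ is the divisor function.

\begin{lemma}\label{counting}
For $x,y\in\cC$, $n\geq1$ and $\delta>0$,
\[
\#\{\g\in\cO(n):|\g.x-y|\leq\delta\}\ll_\e n^\e(1+\delta n).
\]
\end{lemma}

\begin{proof}
Identify $\C$ with $\R+\R\qi$. Write $x=e^{\qi\theta}\qj$, $y=e^{\qi\theta'}\qj$ and $2\g=z+w\qj$, so that $z,w\in\Z[\qi]$ and $|z|^2+|w|^2=4n$. Since $\qj c=\bar c\,\qj$ for $c\in\C$,
\[
2(\g x-y\g)=(\bar we^{\qi\theta'}-we^{-\qi\theta})+(ze^{\qi\theta}-\bar ze^{\qi\theta'})\qj.
\]
The left side has length $2\sqrt n\,|\g.x-y|$. For the $\g$ being counted, it follows that
\[
|\mathrm{Im}(ze^{\qi(\theta-\theta')/2})|\leq\delta\sqrt n,\qquad
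|\mathrm{Im}(we^{-\qi(\theta+\theta')/2})|\leq\delta\sqrt n.
\]
As $|z|,|w|\leq2\sqrt n$, each of $z$ and $w$ is confined to a fixed rectangle centred at $0$ of area $8\delta n$.

Suppose that the Gaussian integers in one of the two rectangles are not collinear. Pick's theorem, applied to their convex hull, shows that there are at most $16\delta n+2$ of them. By \eqref{eq:binary}, each leaves $O_\e(n^\e)$ choices for the other variable.

Otherwise $z=rz_0$ and $w=sw_0$, with $r,s\in\Z$ and fixed nonzero $z_0,w_0\in\Z[\qi]$. Then $|z_0|^2r^2+|w_0|^2s^2=4n$, which has $O_\e(n^\e)$ solutions by \eqref{eq:binary}.
\end{proof}

\section{Kernel estimates}

Let $l\geq1$ and let $p_l$ be the Legendre polynomial of degree $l$. The addition theorem says that $\sum_\psi\psi(x)\overline{\psi(y)}=(2l+1)p_l(\langle x,y\rangle)$, where $\psi$ runs over any orthonormal basis of $\cH_l$. Applying $T_n=T_nT_1$ in the variable $x$ gives
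\begin{equation}\label{eq:pretrace}
K_n(x,y):=\sum_{\psi\in\cB_l}\lambda_\psi(n)\psi(x)\psi(y)
=\frac{2l+1}{24\sqrt n}\sum_{\g\in\cO(n)}p_l(\langle\g.x,y\rangle).
\end{equation}
Integrals over subsets $E\subseteq\cC$ are taken with respect to arc length, and $|E|$ is the length of $E$.

\begin{lemma}\label{kernel}
Let $x,y\in\cC$, let $n\leq16\sqrt l$ be odd, and let $E\subseteq\cC$ be measurable. Then
\[
K_n(x,y)\ll_\e\frac{l^{1+\e}}{\sqrt n}
\qquad\text{and}\qquad
\int_E|K_1(x,y)|\,dy\ll(l|E|)^{1/2}.
\]
\end{lemma}

\begin{proof}
We use the standard bound $|p_l(\cos\omega)|\leq\min(1,(l\sin\omega)^{-1/2})$ for $0\leq\omega\leq\pi$ \cite[Theorems 7.3.1 and 7.3.3]{SZEGO}. For $u,y\in S^2$ it gives
\begin{equation}\label{eq:legendre}
p_l(\langle u,y\rangle)\ll(1+l|u-y|)^{-1/2}+(1+l|u+y|)^{-1/2}.
\end{equation}
Apply Lemma \ref{counting} to $y$ and to $-y$, with $\delta=2^k/l$ for $k=0,1,\dots$. This yields
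\[
\sum_{\g\in\cO(n)}|p_l(\langle\g.x,y\rangle)|
\ll_\e n^\e\sum_{1\leq2^k\leq4l}2^{-k/2}\Big(1+\frac{2^kn}l\Big)
\ll n^\e\Big(1+\frac n{\sqrt l}\Big),
\]
and the first estimate follows.

For the second, let $u\in S^2$ and let $u_0$ be a point of $\cC$ nearest to $u$. Then $|u_0-y|\leq2|u-y|$ for $y\in\cC$, so $\int_E|u-y|^{-1/2}dy\ll|E|^{1/2}$. Now use \eqref{eq:pretrace} and \eqref{eq:legendre}, taking for $u$ the points $\pm\g.x$ with $\g\in\cO^\times$.
\end{proof}

\section{The spectral amplifier}

\begin{prop}[Short sets carry little mass]\label{mass}
Let $l$ be sufficiently large and $\vp\in\cB_l$. For measurable $E\subseteq\cC$ put $X=l^{3/4}|E|$. Then
\[
\int_E\vp^2\ll_\e l^\e(X^{1/2}+X).
\]
\end{prop}

\begin{proof}
Set $P=l^{1/8}$. By Chebyshev's estimates we can form $R\asymp P/\log P$ disjoint pairs $\{p,q\}$ of odd primes in $(P,2P]$. For each pair, \eqref{eq:hecke} gives
\[
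\lambda_\vp(pq)^2=(1+\lambda_\vp(p^2))(1+\lambda_\vp(q^2)),
\]
so $|\lambda_\vp(n)|\geq1/2$ for some $n\in\{p^2,pq,q^2\}$. Choosing one such $n$ for each pair, we get pairwise coprime integers $n_1,\dots,n_R\in(P^2,4P^2]$. Let $s_a$ be the sign of $\lambda_\vp(n_a)$, and define
\[
A(\psi)=\sum_{a=1}^Rs_a\lambda_\psi(n_a),\qquad
K(x,y)=\sum_{\psi\in\cB_l}A(\psi)^2\psi(x)\psi(y).
\]
Then $A(\vp)\geq R/2$, and by \eqref{eq:hecke}
\[
K=RK_1+\sum_a\sum_{\substack{d\mid n_a\\d>1}}K_{d^2}+\sum_{a\neq b}s_as_bK_{n_an_b}.
\]
Every index is at most $16P^4=16\sqrt l$, so Lemma \ref{kernel} applies on $\cC\times\cC$. The middle sum has at most $3R$ terms, each $O_\e(l^{1+\e}/P)$. The last has at most $R^2$ terms, each $O_\e(l^{1+\e}/P^2)$. Thus $K=RK_1+O_\e(l^{1+\e})$ on $\cC\times\cC$.

Write $M=\int_E\vp^2$. Using $2|\vp(x)\vp(y)|\leq\vp(x)^2+\vp(y)^2$, the symmetry of $K$, and Lemma \ref{kernel} again, we find
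\begin{align*}
\frac{R^2M^2}4&\leq\sum_{\psi\in\cB_l}A(\psi)^2\Big(\int_E\vp\psi\Big)^2
=\int_E\int_EK(x,y)\vp(x)\vp(y)\,dx\,dy\\
&\leq M\sup_{x\in\cC}\int_E|K(x,y)|\,dy
\ll_\e M\big(R(l|E|)^{1/2}+l^{1+\e}|E|\big).
\end{align*}
Since $R\gg l^{1/8}/\log l$, the Proposition follows.
\end{proof}

\section{Angular momentum and a negative correlation}

This section uses only invariance under $\cO^\times$. We abbreviate $f(e^{\qi\theta}\qj)$ to $f(\theta)$ and set
\[
\alpha=\frac{2\pi}{\sqrt3},\qquad h=\frac\alpha{l+1}.
\]
The constant $\alpha$ is chosen so that
\begin{equation}\label{eq:cosine}
\frac{\cos\alpha t}{\sqrt{1-t^2}}\leq1-4t^2\qquad(|t|<1).
\end{equation}
To see this, write $|t|=\sin\beta$ with $0\leq\beta<\pi/2$. At $\beta=\pi/3$ we have $\alpha\sin\beta=3\beta=\pi$. Since $\sin\beta$ increases and $(\sin\beta)/\beta$ decreases, $\alpha\sin\beta$ always lies between $3\beta$ and $\pi$. Therefore $\cos(\alpha\sin\beta)\leq\cos3\beta=(1-4\sin^2\beta)\cos\beta$, which is \eqref{eq:cosine}.

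\begin{prop}[Negative correlation]\label{correlation}
Let $l\geq4$ be even and let $f\in\cH_l^{\cO^\times}$ be real, with $\|f\|_{L^2(S^2)}=1$. Then
\[
\int_0^{2\pi}f(\theta)f(\theta+h)\,d\theta\leq-\frac83+O(1/l),
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
Let $Y_m$, $|m|\leq l$, be the standard orthonormal basis of $\cH_l$ with pole $\qi$, so that $Y_m$ depends on the longitude $\theta$ through the factor $e^{im\theta}$. Write $f=\sum a_mY_m$. Invariance under the half-turn about $\qi$ gives $a_m=0$ for odd $m$.

Let $L_1,L_2,L_3$ be the infinitesimal rotations about the coordinate axes. The operator $-\sum L_j^2$ is the Laplacian, so $\sum\|L_jf\|^2=l(l+1)$. The unit $\frac12(1+\qi+\qj+\qk)$ fixes $f$ and permutes the axes cyclically, so the three summands are equal. Hence
\begin{equation}\label{eq:moments}
\sum_m|a_m|^2=1,\qquad\sum_mm^2|a_m|^2=\|L_1f\|^2=\frac{l(l+1)}3.
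\end{equation}

Let $w_m$ be the constant value of $|Y_m|^2$ on $\cC$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\frac1{2\pi}\int_0^{2\pi}f(\theta)f(\theta+h)\,d\theta=\sum_m|a_m|^2w_m\cos mh.
\end{equation}
The addition theorem gives $\sum_mw_me^{im\theta}=(2l+1)p_l(\cos\theta)$. Expanding the generating function $\sum_lp_l(\cos\theta)r^l=(1-re^{i\theta})^{-1/2}(1-re^{-i\theta})^{-1/2}$, we obtain for even $m$
\[
w_m=(2l+1)\,g_{(l+m)/2}\,g_{(l-m)/2},\qquad g_j=4^{-j}\binom{2j}j.
\]
Wallis' inequalities $\pi j\leq g_j^{-2}\leq\pi(j+\frac12)$ now give
\[
\frac{2(2l+1)}{\pi\sqrt{(l+1)^2-m^2}}\leq w_m\leq\frac{2(2l+1)}{\pi\sqrt{l^2-m^2}},
\]
where the upper bound is void for $|m|=l$.

Put $t=m/(l+1)$ and $\kappa=2(2l+1)/(\pi(l+1))$, so that $mh=\alpha t$ and $\kappa=4/\pi+O(1/l)$. If $|t|\leq1/2$, then $w_m=\kappa(1-t^2)^{-1/2}+O(1/l)$. If $1/2<|t|<1$, then $w_m\geq\kappa(1-t^2)^{-1/2}$ and $\cos\alpha t<0$. In both cases \eqref{eq:cosine} shows that
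\[
w_m\cos mh\leq\kappa\Big(1-\frac{4m^2}{(l+1)^2}\Big)+O(1/l).
\]
By \eqref{eq:moments}, the right side of \eqref{eq:parseval} is therefore at most $\frac4\pi(1-\frac43)+O(1/l)$. Multiplying by $2\pi$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{coro}}

\begin{proof}[Proof of Theorem \ref{main}]
As $\cN(\vp)\geq1$, we may assume that $l$ is large. Normalize $\vp$ and extend it to a basis $\cB_l$, which is possible because the $T_n$ are self-adjoint and commute. By Proposition \ref{correlation}, $\vp|_\cC$ is a trigonometric polynomial taking both signs. Let $S$ be its number of sign changes on $\cC$. These points cut $\cC$ into $S$ arcs of alternating sign, so $\cN(\vp)\geq S/2$ by Lemma \ref{topology}.

Let $E$ consist of the points of $\cC$ within arc length $h$ of a sign change. Then $|E|\leq2hS$, so $X=l^{3/4}|E|\ll Sl^{-1/4}$. Whenever $\vp(\theta)\vp(\theta+h)<0$, both $\theta$ and $\theta+h$ belong to $E$. Proposition \ref{correlation}, the Cauchy--Schwarz inequality and Proposition \ref{mass} give, in turn,
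\[
1\leq-\int_0^{2\pi}\vp(\theta)\vp(\theta+h)\,d\theta\leq\int_E\vp^2\ll_\e l^\e(X^{1/2}+X).
\]
Hence $X\gg_\e l^{-2\e}$, and so $S\gg_\e l^{1/4-2\e}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The second part of Theorem \ref{magee} is immediate from Theorem \ref{main}. The first follows by summing over $\cB_l$, once we know that $|\cB_l|\gg l$. A rotation through $\omega$ has trace $\sum_{|m|\leq l}e^{im\omega}$ on $\cH_l$. The group $\cO^\times/\{\pm1\}$ consists of the identity, three half-turns and eight rotations of order three. For even $l$ their traces are $2l+1$, $1$ and at least $-1$, respectively. Averaging the trace over the group gives $|\cB_l|\geq(l-2)/6$.
\end{proof}

\section{Notation}

\begin{center}
\begin{tabular}{ll}
$f\ll_\e g$ & $|f|\leq cg$ with $c$ depending only on $\e$.\\
$f\asymp g$ & Both $f\ll g$ and $g\ll f$.\\
$\cC$ & The equator $x_1=0$, with arc length measure.\\
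$|x-y|$ & Euclidean distance between quaternions.\\
$\lambda_\psi(n)$ & The eigenvalue of the normalized operator $T_n$ on $\psi$.\\
$K_n$ & The kernel of $T_n$ on $\cH_l$, as in \eqref{eq:pretrace}.
\end{tabular}
\end{center}

\end{document}
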